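# The Margulis–Zimmer conjecture for higher rank lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every commensurated subgroup of an irreducible lattice in a higher rank semisimple Lie group is finite or of finite index. This was known for non-uniform lattices. More generally, we prove the Margulis–Zimmer conjecture for all $S$-arithmetic groups over number fields that are noncompact at some archimedean place, including $\mathrm{SL}_2(\mathbb Z[1/p])$. We also obtain a common generalization of this result and the Frączyk–Gelander theorem for simple Lie groups. The main tool is a multiplicative ergodic theorem for compact open subgroups.

## 1. Introduction

Margulis' normal subgroup theorem says that an infinite normal subgroup of an irreducible higher rank lattice has finite index. There are three classical ways to weaken normality.

The first is to ask that the subgroup be *confined*, meaning that its locally symmetric space has bounded injectivity radius. Frączyk and Gelander [FG] proved that confined discrete subgroups of higher rank simple Lie groups are lattices. See [BGL] for products and [GMSY] for a quantitative version. The second is to consider invariant random subgroups. For lattices with property (T) these were classified by Stuck and Zimmer [SZ], and Machado and Yifrach [MY] recently removed that assumption.

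The third is to ask that $\Lambda$ be *commensurated* by $\Gamma$, that is, $[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]<\infty$ for all $\gamma\in\Gamma$. The theorems above do not apply, since conjugates of $\Lambda$ could a priori converge to the trivial group. The Margulis–Zimmer conjecture, from the late 1970s, predicts that higher rank $S$-arithmetic groups have only the obvious commensurated subgroups; see [SW].

Over number fields, the known results are as follows. Venkataramana [Ve] treated arithmetic groups of $\mathbb Q$-rank at least two. Shalom and Willis [SW] treated Chevalley groups of archimedean rank at least two. Shalom, Venkataramana and Willis [SVW] recently treated all non-uniform groups of archimedean rank at least two, and they state that $\mathrm{SL}_2(\mathbb Z[1/p])$ is open. All these proofs use unipotent elements of the lattice. To my knowledge, no cocompact case was known.

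**Theorem A.** *Let $\mathbf G$ be a simply connected, absolutely almost simple group over a number field $k$, with $\mathbf G(k_v)$ noncompact for some archimedean $v$. Let $S$ be a finite set of places containing the set $S_\infty$ of archimedean places, with $\sum_{v\in S}\operatorname{rank}_{k_v}\mathbf G\ge2$. Let $\Gamma\le\mathbf G(k)$ be commensurable with $\mathbf G(\mathcal O_S)$. Then every infinite commensurated subgroup of $\Gamma$ is commensurable with $\mathbf G(\mathcal O_{S'})$ for some $S_\infty\subseteq S'\subseteq S$.*

Margulis' arithmeticity theorem and the case $S=S_\infty$ give the following.

**Corollary B.** *Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group with finite centre, no compact factors and real rank at least two. Then every commensurated subgroup of $\Gamma$ is finite or of finite index. Hence every homomorphism from $\Gamma$ to a totally disconnected locally compact group has discrete or relatively compact image.*

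The second assertion follows because the preimage of a compact open subgroup is commensurated. For simple groups we prove more.

**Theorem C.** *Let $G$ be a connected centre-free simple Lie group of real rank at least two.*

1. *Suppose a lattice $\Gamma$ of $G$ is embedded in an arbitrary group $\Theta$ and commensurates a subgroup $\Lambda\le\Theta$. Then $\Gamma$ normalizes a subgroup commensurable with $\Lambda$.*
2. *An infinite discrete subgroup of $G$ is a lattice if and only if it is commensurated by some confined discrete subgroup of $G$.*

Part 2 contains both the main theorem of [FG], which its proof uses, and Corollary B for $G$. The conjecture is also posed over function fields and for groups that are compact at all archimedean places. We do not treat those cases.

**Method.** We study the growth of $\log[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]$ along flows on $\Gamma\backslash G$. The growth rate is the mean logarithm of a cocycle that takes *rational* values and extends to the centralizer of the flow (§3). In higher rank such a cocycle is cohomologous to a character. A real flow has no nontrivial character with values in $\mathbb Q_{>0}$, so the growth rate is zero (§4). For simple groups, property (T) then bounds the indices (§5). In general we make the growth estimate uniform and prove property (T) for a completion of the lattice (§§6–8).

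Section 3 is a stationary analogue of Willis' theory of the scale [Wi], and of its description through contraction groups [BW]. Lemma 4.1 is a form of the higher rank trick of Katok and Spatzier [KS]. The outline "zero exponents, then property (T)" is that of Brown, Fisher and Hurtado [BFH]. The use of reduced cohomology and completions follows [Sh, CS, FMvL].

## 2. Setting

Let $\mathbf G,k,S,\Gamma$ be as in Theorem A. Passing to finite index, we assume $\Gamma\le\mathbf G(\mathcal O_S)$. Let $G=G_\infty\times G_f$ be the product of the noncompact groups $G_v=\mathbf G(k_v)$, $v\in S$, split into archimedean and finite places. We call these $G_v$ the *factors*. The group $\Gamma$ is a lattice in $G$ and embeds in each factor.

Put $X=\Gamma\backslash G$, with invariant probability measure $m$, and write $(g\varphi)(x)=\varphi(xg)$. Let $|g|=\operatorname{dist}(o,go)$ for a base point $o$ in the product of the symmetric spaces and buildings. Constants $C$ may change from line to line. A *tdlc group* is a second countable, totally disconnected, locally compact group.

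### Standard facts

**(F1)** Each factor is perfect, and simple modulo its finite centre. The group $\Gamma$ is Zariski dense and projects densely to every proper subproduct of $G$. It is finitely generated, has finite abelianization, and its infinite normal subgroups have finite index [Ma].

**(F2)** If no factor has invariant vectors in a unitary representation of a product of factors, then the matrix coefficients vanish at infinity [HM]. In particular $G$ is mixing on $X$.

**(F3)** The word length of $\gamma\in\Gamma$ is at most $C(1+|\gamma|)$ [LMR].

**(F4)** If the indices $[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]$ are bounded as $\gamma$ ranges over a group, then that group normalizes a subgroup commensurable with $\Lambda$ [Sc, BL].

**(F5)** Each factor has *spectral gap*: it has no almost invariant vectors in $L^2_0(X)$.

For $\mathbf G(\mathcal O_S)$, fact (F5) is Clozel's property $(\tau)$ [Cl]. It passes to a subgroup of finite index $n$ as follows (compare [KM]). If it failed, ergodicity would give $n+1$ orthonormal vectors in $L^2_0(X)$, as nearly invariant as we like. For a unit vector $\varphi$ in their span, take the root mean square of $\varphi$ over the fibres of $X\to\mathbf G(\mathcal O_S)\backslash G$. This is an almost invariant nonnegative unit vector, so it is close to $1$. By polarization, the fibrewise Gram matrix of the $n+1$ vectors is $L^1$-close to the identity. But its rank is at most $n$.

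Given a closed subgroup $L\le G$ with spectral gap, $\mu$ will denote a symmetric probability measure on $L$ whose density is continuous, compactly supported, and positive on a generating identity neighbourhood. Then $\|\mu\|<1$ on $L^2_0(X)$. We record two consequences.

First, put $r(\Gamma g)=\min_\gamma|\gamma g|$. The sets $\{r\le1\}$ and $\{r>1+Cn\}$ cannot be joined by $n$ steps of $\mu$. Hence, for some $c>0$,
$$m\{r>t\}\le Ce^{-ct}.\tag{2.1}$$

Second, for every $M$ there is $M'$ with the following property. If $t\ge1$, $n=\lceil M't\rceil$, and $\nu\le e^{Mt}m$ is a probability measure, then
$$\Big|\iint\varphi(xw)\,d\nu(x)\,d\mu^n(w)-\int\varphi\,dm\Big|\le e^{-t}\|\varphi\|_2.\tag{2.2}$$

### Growth of indices

Fix a homomorphism from $\Gamma$ to a tdlc group $H$, which we omit from the notation, and a compact open subgroup $U\le H$. For compact open subgroups $V,W$, put
$$\delta(V,W)=\log[V:V\cap W],\qquad d(\gamma)=\delta(U,\gamma U\gamma^{-1}).$$
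The function $\delta$ satisfies the triangle inequality. Since $\Gamma$ has finite abelianization, conjugation by $\Gamma$ preserves Haar measure on $H$. So $d$ is symmetric and subadditive.

The main example comes from a commensurated subgroup $\Lambda\le\Gamma$. Its *completion* $H$ is the closure of $\Gamma$ in $\operatorname{Sym}(\Gamma/\Lambda)$, and $U$ is the stabilizer of the trivial coset. Whenever $\Gamma$ is dense in $H$ and $\Lambda$ is the preimage of $U$, we have $d(\gamma)=\log[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]$.

Choose a Borel map $g\mapsto[g]\in\Gamma$ with $[\gamma g]=\gamma[g]$ and $|[g]^{-1}g|=r(\Gamma g)$. Define
$$U(g)=[g]U[g]^{-1},\qquad D(g,g')=\delta(U(g),U(g')),$$
$$F_h(\Gamma g)=D(g,gh),\qquad \ell(h)=\int F_h\,dm.$$
Then $D$ is a $\Gamma$-invariant pseudometric on $G$, and $D(e,\gamma)=d(\gamma)+O(1)$. By (F3) and (2.1),
$$F_h(x)\le C(1+r(x)+|h|),\qquad\|F_h\|_2\le C(1+|h|).\tag{2.3}$$
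The function $\ell$ is subadditive, so the *exponent* $s(a)=\lim_n\ell(a^n)/n$ exists. Call a product of factors *slow* if $\ell(h)=o(|h|)$ on it. A product of slow factors is slow.

**Lemma 2.1.** *Suppose $s(a)=0$ for some $a\in G$ whose component in $G_v$ satisfies $|a_v^n|\ge cn$ with $c>0$. Then $G_v$ is slow.*

*Proof.* Choose a maximal split torus in each factor $G_w$. Let $A_w$ be its identity component if $w$ is archimedean, and otherwise the group of values of its cocharacters at a uniformizer. Put $A=\prod A_w$. The Cartan decomposition gives $G=\Omega A\Omega$ with $\Omega$ compact.

On $A$ the function $s$ is subadditive, homogeneous and at most $C|\cdot|$. So it extends to a seminorm on the real vector space $\bigoplus\mathfrak a_w$ spanned by $A$. This seminorm is Weyl invariant, because $s$ is conjugation invariant. The Weyl group of $G_v$ acts irreducibly on $\mathfrak a_v$, so $s$ is either zero or a norm there.

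Suppose it is a norm. Averaging over the Weyl groups of the other factors gives $\ell(b)\ge s(b)\ge s(b_v)\ge c'|b_v|$ for $b\in A$. Hence $\ell(g)\ge c'|g_v|-C$ on $G$, which contradicts $s(a)=0$. So $s$ vanishes on $\mathfrak a_v$. Subadditivity along a basis gives $\ell=o(|\cdot|)$ on $A_v$, and hence on $G_v$. ∎

## 3. An ergodic theorem for compact open subgroups

**Theorem 3.1.** *Let $a\in G$ have centralizer $Z$. There is a measurable map $J:Z\times X\to\mathbb Q_{>0}$ such that:*

1. *$J(zz',x)=J(z,x)J(z',xz)$ for all $z,z'\in Z$ and almost all $x$;*
2. *$J(z,x)$ is a quotient of two positive integers, each at most $e^{F_z(x)}$;*
3. *$\int\log J(a,x)\,dm(x)=s(a)$.*

*Proof.* For a closed subgroup $N\le H$ and compact open subgroups $V,W$, set
$$j_N(V,W)=\log\frac{[N\cap W:N\cap V\cap W]}{[N\cap V:N\cap V\cap W]}.$$
This is the logarithm of the ratio of the Haar measures of $N\cap W$ and $N\cap V$ in $N$. Therefore
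$$j_N(V,W)+j_N(W,W')=j_N(V,W'),\qquad-\delta(V,W)\le j_N(V,W)\le\delta(W,V).\tag{3.1}$$
The two indices count the cosets of $V\cap W$, in $W$ and in $V$ respectively, that meet $N$. These cosets are compact and open. So each index is continuous in $N$ under decreasing intersections and under closures of increasing unions.

A *field* is a Borel map $N$ from $G$ to the Chabauty space of closed subgroups of $H$ with $N(\gamma g)=\gamma N(g)\gamma^{-1}$. Indices formed from fields are functions on $X$, and all integrals below are over $X$.

Call a field $V$ of compact open subgroups *admissible* if $V(g)\le U(g)$ and $\delta(U(g),V(g))$ is integrable. Write $V_i(g)=V(ga^i)$ and $U_i(g)=U(ga^i)$. For an interval $I$ of integers put $V_I=\bigcap_{i\in I}V_i$. By the triangle inequality,
$$\int\delta(V_n,V_0)=ns(a)+o(n).\tag{3.2}$$

Suppose a field $N$ satisfies $N(ga)=N(g)$. By (3.1),
$$\int j_N(V_0,V_1)=\int j_N(U_0,U_1)\le s(a).\tag{3.3}$$
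Indeed, the two integrands differ by the coboundary of an integrable function, and $n\int j_N(U_0,U_1)=\int j_N(U_0,U_n)\le\ell(a^n)$.

**Step 1: a field attaining equality.** Let $V$ be admissible. The groups $N_n=V_{[n,\infty)}$ increase with $n$. Let $N^V$ be the closure of their union. Then $N^V(ga)=N^V(g)$. We claim that equality holds in (3.3) for $N^V$.

The numbers $h_i=\int\log[V_{[1,i]}:V_{[0,i]}]$ decrease to $h_\infty=\int\log[N_1:N_0]$. Multiplicativity of indices and invariance of $m$ give
$$\int\log[V_n:V_{[0,n]}]=\sum_{i=1}^nh_i=nh_\infty+o(n),\qquad\int\log[N_n:N_0]=nh_\infty.$$
Inside $V_n$ we have the inclusion of sets $N_nV_{[0,n]}\subseteq N_n(V_n\cap V_0)$. Comparing their Haar measures, and using $N_n\cap V_{[0,n]}=N_0$, we get
$$\frac{[N_n:N_0]}{[V_n:V_{[0,n]}]}\le\frac{[N_n:N_n\cap V_0]}{[V_n:V_n\cap V_0]}.$$
Take logarithms, integrate, and use (3.2). This gives
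$$\int\log[N_n:N_n\cap V_0]\ge ns(a)-o(n).$$
Since $N_n\le V_n$, the integrand equals $j_{N_n}(V_0,V_n)=\sum_{i=0}^{n-1}j_{N_n}(V_i,V_{i+1})$. By invariance of $m$ again,
$$\frac1n\sum_{i=1}^n\int j_{N_i}(V_0,V_1)\ge s(a)-o(1).$$
By dominated convergence, the summands tend to $\int j_{N^V}(V_0,V_1)$. This proves the claim.

**Step 2: invariance under the centralizer.** Let $\{z_1=e,z_2,\dots\}$ be a countable dense subgroup of $Z$. The fields $V^{(n)}(g)=\bigcap_{i\le n}U(gz_i)$ are admissible and decrease with $n$. Put
$$N=\bigcap_nN^{V^{(n)}}.$$
Step 1 and dominated convergence give $\int j_N(U_0,U_1)=s(a)$.

Let $z$ be one of the $z_i$. It commutes with $a$, so for each $n$ there is $n'$ with $V^{(n')}(ga^i)\le V^{(n)}(gza^i)$ for all $g$ and $i$. Hence $N(g)\le N(gz)$. Applying this to $z^{-1}$ gives equality. Translations are continuous in $L^1_{\rm loc}(G)$, so for every $z\in Z$ we have $N(gz)=N(g)$ almost everywhere.

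Define $\log J(z,\Gamma g)=j_{N(g)}(U(g),U(gz))$. The three properties follow. ∎

## 4. Archimedean exponents vanish

**Lemma 4.1.** *Let $B,L\le G$ be commuting closed subgroups, with $B$ ergodic on $X$ and $L$ semisimple with spectral gap. Let $c:BL\to L^2(X)$ be measurable and locally bounded, with $c(zz')=c(z)+zc(z')$. Then $\chi(z)=\int c(z)\,dm$ is a homomorphism, and there is $f\in L^2(X)$ with*
$$c(z)=\chi(z)+zf-f\qquad(z\in BL).$$

*Proof.* Integrating the cocycle identity shows that $\chi$ is a homomorphism. Put $c_0=c-\chi$. For $b\in B$ and $l\in L$, commutation gives
$$(1-l)c_0(b)=(1-b)c_0(l).$$
Set $f=-(1-\mu)^{-1}\int c_0(l)\,d\mu(l)$. Integrating the last identity over $l$ gives $c_0(b)=bf-f$. The same identity then shows that $c_0(l)-(lf-f)$ is $B$-invariant. It has mean zero, so it vanishes. ∎

**Proposition 4.2.** *Every archimedean factor $G_v$ is slow.*

*Proof.* We first find a nontrivial split one-parameter subgroup $(a_t)$ of $G_v$ that commutes with a semisimple group $L$ having spectral gap. If $G$ has another factor, take that factor as $L$.

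Otherwise $G$ is simple of rank at least two. Take $(a_t)$ in the kernel of a restricted root, and let $L$ be a subgroup locally isomorphic to $\mathrm{SL}_2(\mathbb R)$ attached to that root. A tensor power of $L^2_0(X)$ is contained in a multiple of the regular representation of $G$ [Co]. Since $L$ is nonamenable, it has spectral gap.

Apply Theorem 3.1 to $a_1$. For a prime $p$, let $c_p(z)(x)\in\mathbb Z$ be the $p$-adic valuation of $J(z,x)$. Each $c_p$ is a cocycle, and
$$\sum_p|c_p(z)|\log p\le2F_z.\tag{4.1}$$
By Lemma 4.1, $c_p(a_t)=\chi_p(a_t)+a_tf_p-f_p$ with $f_p$ real. The left side is integer valued, so
$$a_te^{2\pi if_p}=e^{-2\pi i\chi_p(a_t)}e^{2\pi if_p}.$$
Mixing forces $\chi_p(a_t)\in\mathbb Z$ for all $t$. Thus $\chi_p(a_1)=n\chi_p(a_{1/n})$ is divisible by every $n$, and so it is zero. By (4.1) we may sum over $p$ to get
$$s(a_1)=\sum_p\chi_p(a_1)\log p=0.$$
Now apply Lemma 2.1. ∎

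## 5. Simple groups

**Lemma 5.1.** *Let a group $\Delta$ map to $H$, and suppose that conjugation by $\Delta$ preserves the Haar measure $m_H$ and fixes a nonzero vector of $L^2(H)$. Then $d$ is bounded on $\Delta$.*

*Proof.* A level set of the vector is an essentially invariant set $E$ of finite positive measure. The function $h\mapsto m_H(E\cap hE)$ is continuous, $\Delta$-invariant, positive at $e$, and vanishes at infinity. So there is a compact $\Delta$-invariant identity neighbourhood $\Omega$.

Choose an open subgroup $V\le U$ contained in $\Omega$. Every $\gamma V\gamma^{-1}$ lies in $\Omega$, which is covered by finitely many cosets of $V$. Hence $\delta(\gamma V\gamma^{-1},V)$ is bounded, and so is $d$. ∎

**Proposition 5.2.** *If $G$ has only one factor, then $d$ is bounded on $\Gamma$.*

*Proof.* Normalize $m_H(U)=1$. Let $\Pi$ be the representation of $G$ induced from the conjugation representation of $\Gamma$ on $L^2(H)$. The map $\xi(g)=1_{U(g)}$ is a unit vector of $\Pi$, and
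$$\langle\Pi(h)\xi,\xi\rangle=\int e^{-F_h}\,dm\ge e^{-\ell(h)}.$$
Take $\mu$ on $G$. By Proposition 4.2, $\langle\Pi(\mu)^n\xi,\xi\rangle\ge e^{-o(n)}$, so $\|\Pi(\mu)\|=1$. Since $G$ has property (T), $\Pi$ has a nonzero invariant vector. Equivalently, $\Gamma$ fixes a nonzero vector of $L^2(H)$. Apply Lemma 5.1. ∎

**Proof of Theorem C.** (1) We may assume $\Theta=\langle\Gamma,\Lambda\rangle$. Then $\Theta$ commensurates $\Lambda$ and $\Theta/\Lambda$ is countable. Let $H$ be the closure of $\Theta$ in $\operatorname{Sym}(\Theta/\Lambda)$. By arithmeticity, Proposition 5.2 applies to a finite index subgroup of $\Gamma$. So $d$ is bounded on $\Gamma$, and (F4) applies.

(2) A lattice is confined and commensurates itself. Conversely, let an infinite discrete subgroup $\Lambda$ be commensurated by a confined discrete subgroup $\Gamma$. By [FG, Theorem 1.1], $\Gamma$ is a lattice. By (1), it normalizes an infinite discrete subgroup $\Lambda'$ commensurable with $\Lambda$.

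The normalizer of $\Lambda'$ is closed, and its Lie algebra is an ideal by Borel density. It is not all of $G$, so it is discrete. As it contains $\Gamma$, it is a lattice. By the normal subgroup theorem, $\Lambda'$ has finite index in it. ∎

This already proves Corollary B for simple Lie groups. The rest of the paper concerns products.

## 6. Uniform growth in products

**Lemma 6.1.** *Let $G=G_1\times G_2$ be a decomposition into nontrivial subproducts, with $G_1$ slow, and take $\mu$ on $G_1$. For every compact $\Omega\subset G$,*
$$\sup_{g\in\Gamma\Omega}\int D(g,gw)\,d\mu^n(w)=o(n).$$

*Proof.* We may take $g\in\Omega$. Let $w$ have law $\mu^n$, and let $u=(u_1,u_2)$ be independent of $w$ and uniform in a compact product neighbourhood of $e$. Then
$$D(g,gw)\le D(g,gu)+F_{u_1^{-1}w}(\Gamma gu)+D(gwu_2,gw).$$
The first term is bounded.

For the second term, the law of $\Gamma gu$ is at most $Cm$. Given $u$, the law of $u_1^{-1}w$ is at most $C\mu'*\mu^{n-1}$, for a fixed compactly supported probability measure $\mu'$ on $G_1$. So the mean of this term is at most $C\int\ell\,d(\mu'*\mu^{n-1})=o(n)$.

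Finally, the law of $\Gamma gwu_2$ is at most $Cm$ for $n=1$, and therefore for all $n$. So the third term has bounded mean by (2.3). ∎

**Lemma 6.2.** *An infinite commensurated subgroup $\Lambda\le\Gamma$ is Zariski dense, and is unbounded in every archimedean factor. If it is unbounded in a nonarchimedean factor $G_v$, then some $\lambda\in\Lambda$ satisfies $|\lambda_v^n|\ge cn$ with $c>0$.*

*Proof.* The identity component of the Zariski closure of $\Lambda$ is nontrivial and normalized by $\Gamma$, so it equals $\mathbf G$. If $\Lambda$ had compact closure in an archimedean factor, the Lie algebra of this closure would be nonzero and normalized by $\Gamma$. By Borel density it would be an ideal, which is impossible.

Let $v$ be finite. By Burnside's theorem, $\operatorname{Ad}\Lambda$ spans the full matrix algebra. If all eigenvalues of all $\operatorname{Ad}\lambda_v$ had absolute value at most $1$, the traces would be bounded. Nondegeneracy of the trace form would then make $\Lambda$ bounded in $G_v$. An element with an eigenvalue of larger absolute value has the required growth. ∎

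**Proposition 6.3.** *Let $\Lambda\le\Gamma$ be the preimage of $U$. Every factor in which $\Lambda$ is unbounded is slow.*

*Proof.* By Proposition 4.2, we need only consider a finite place. Take $\lambda=(\lambda_\infty,a)\in G_\infty\times G_f$ from Lemma 6.2. By Lemma 2.1, it suffices to show $s(a)=0$.

Apply Theorem 3.1 to $a$, and then Lemma 4.1 to $\log J$, with $B=\langle a\rangle$ and $L=G_\infty$. Since $G_\infty$ is perfect, we obtain $f\in L^2(X)$ such that
$$|ns(a)+f(xha^n)-f(x)|\le F_{ha^n}(x)\tag{6.1}$$
for all $n\in\mathbb Z$ and almost all $(x,h)\in X\times G_\infty$.

We claim that if sets $E_n$ lie in a fixed compact subset of $G$ and have Haar measure at least $e^{-Mn}$, then the average of $|f(\Gamma g)|$ over $E_n$ is $o(n)$. Indeed, (6.1) with exponent $0$ gives
$$|f(\Gamma g)|\le|f(\Gamma gw)|+D(g,gw)$$
for almost all $g\in G$ and $w\in G_\infty$. Average over $g\in E_n$ and over $w$ with law $\mu^{\lceil M'n\rceil}$. The first term contributes $O(1)$ by (2.2), and the second contributes $o(n)$ by Lemma 6.1.

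Fix a compact identity neighbourhood $\Omega\subset G_\infty$ and a compact open subgroup $K\le G_f$. The index of $K\cap a^nKa^{-n}$ in $K$ is at most $C^n$. Choose $u,u'\in\Omega$ and $\kappa\in K\cap a^nKa^{-n}$ independently and uniformly, and put
$$g=(u,\kappa),\qquad g'=(u',a^{-n}\kappa a^n).$$
Then $\lambda^ng'=gha^n$, where $h=u^{-1}\lambda_\infty^nu'$. Since $d(\lambda^n)=0$, inequality (6.1) gives, almost surely,
$$ns(a)\le|f(\Gamma g)|+|f(\Gamma g')|+D(g,\lambda^ng')\le|f(\Gamma g)|+|f(\Gamma g')|+C.$$
By the claim, the right side has mean $o(n)$. ∎

**Proposition 6.4.** *If $G$ is slow and has at least two factors, then $d(\gamma)=o(|\gamma|)$ on $\Gamma$.*

*Proof.* Write $G=G_1\times G_2$, and fix a compact product neighbourhood $\Omega_0$ of $e$. We first show that, for every compact $\Omega\subset G$,
$$D(g,gh)=o(t)\quad\text{uniformly for }g,gh\in\Gamma\Omega,\ \ h\in G_1\cup G_2,\ \ |h|\le t.\tag{6.2}$$
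By symmetry take $h\in G_2$, and take $\mu$ on $G_1$. The set $\Omega_0\cap h\Omega_0h^{-1}$ has measure at least $e^{-Mt}$ for large $t$. Let $u$ be uniform in this set, and put $g'=gu$. Then $g'h\in gh\Omega_0$. For $w\in G_1$,
$$D(g,gh)\le C+D(g',g'w)+F_h(\Gamma g'w)+D(g'hw,g'h).$$
Let $w$ have law $\mu^{\lceil M't\rceil}$. The two terms involving $D$ on the right have mean $o(t)$, by Lemma 6.1. By (2.2), the remaining term has mean at most $\ell(h)+e^{-t}\|F_h\|_2=o(t)$. This proves (6.2).

Now let $\gamma=\gamma_1\gamma_2$ with $\gamma_i\in G_i$, and let $t=|\gamma|$ be large. Let $u=(u_1,u_2)$ be uniform in $\Omega_0$. Balls of radius $O(t)$ contain $e^{O(t)}$ lattice points, so the laws of $\Gamma u$ and $\Gamma\gamma_2u$ are at most $e^{Mt}m$.

Fix a compact subset of $X$ of measure greater than $3/4$. By (2.2), there are $u\in\Omega_0$ and $w_0\in G_1$ with $|w_0|\le Ct$ such that both $\Gamma uw_0$ and $\Gamma\gamma_2uw_0$ lie in this set. Put $w=u_1w_0$. Then the four points
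$$e,\quad w,\quad w\gamma_2,\quad\gamma$$
lie in $\Gamma\Omega$, for a compact $\Omega$ independent of $\gamma$. Consecutive points differ by elements of $G_1\cup G_2$ of length $O(t)$. Apply (6.2) three times. ∎

## 7. Property (T) for completions

In the next two lemmas, $\Delta$ is a group with a finite symmetric generating set $\Sigma\ni e$, mapped densely to a unimodular tdlc group $O$. Let $U\le O$ be compact open, and let $|\cdot|_O$ be word length in $O$ with respect to $U\Sigma U$. By density there is a finite set $\Sigma'\subset\Delta$ with $U\Sigma U=\Sigma'U$. Hence $(U\Sigma U)^n=(\Sigma')^nU$.

**Lemma 7.1.** *If $O$ has property (T) and $d$ is sublinear in the word length of $\Delta$, then $d$ is bounded on $\Delta$.*

*Proof.* The function $d$ extends to a $U$-bi-invariant function on $O$, and it is $o(n)$ on $(U\Sigma U)^n$. Let $\eta$ be normalized Haar measure on $U\Sigma U$, and let $\pi$ be the conjugation representation on $L^2(O)$. Then $\langle\pi(\eta)^n1_U,1_U\rangle\ge e^{-o(n)}$. Property (T) gives a nonzero invariant vector, and Lemma 5.1 applies. ∎

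**Lemma 7.2.** *There are an open subgroup $W\le U$ and a finite set $E\subset\Delta$ with the following property. Let $O$ act continuously by affine isometries on a Hilbert space, let $\xi$ be a point, and put $\beta(\gamma)=\gamma\xi-\xi$. Then some $U$-fixed point $\xi'$ satisfies*
$$\|h\xi'-\xi'\|\le3|h|_O\max_{\gamma\in E}\|P_W\beta(\gamma)\|\qquad(h\in O).$$
*Here $P_W$ is the projection onto the $W$-invariant vectors of the linear part of the action.*

*Proof.* Put $W=\bigcap_{\sigma\in\Sigma}\sigma U\sigma^{-1}$. Let $E$ contain $\Sigma$ and representatives in $\Delta$ for each $W\backslash\sigma U\sigma^{-1}$. Denote the maximum in the statement by $\varepsilon$. For a compact open subgroup $V$, put $\xi_V=\int_Vv\xi\,dv$.

Let $V=\sigma U\sigma^{-1}$. The vector $\xi_V-\xi_W$ is an average of vectors $P_W\beta(\gamma)$ with $\gamma\in E$, so its norm is at most $\varepsilon$. Taking $\sigma=e$ gives the same bound for $\xi_U-\xi_W$. Also $\sigma\xi_U-\xi_V=P_V\beta(\sigma)$ has norm at most $\varepsilon$. So $\|\sigma\xi_U-\xi_U\|\le3\varepsilon$, and we take $\xi'=\xi_U$. ∎

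We use two theorems of Shalom [Sh, Theorems 6.1 and 4.1].

**(S1)** A compactly generated second countable locally compact group has property (T) if every continuous affine isometric action on a Hilbert space has almost fixed points.

**(S2)** Suppose $G$ has at least two factors. A unitary representation of $\Gamma$ with nonzero reduced first cohomology has a subrepresentation that extends continuously to $G$, factors through one factor $G_v$, and has nonzero reduced first cohomology for $G_v$.

The square-integrability that (S2) requires for non-uniform lattices follows from (F3) and (2.1). By (S1) and Lemma 7.2, *the group $O$ has property (T) provided that $\Delta$ has almost fixed points in every continuous affine isometric action of $O$.*

**Proof of Theorem A.** Let $\Lambda\le\Gamma$ be infinite and commensurated. Let $S'$ consist of $S_\infty$ and the finite places at which $\Lambda$ is unbounded. A finite index subgroup of $\Lambda$ lies in $\mathbf G(\mathcal O_{S'})$. We must show that it has finite index there.

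If the total rank over $S'$ is one, then $G_\infty$ has rank one and $\Lambda$ is bounded in $G_f$. We treat this case in §8.

Otherwise, replace $S$ by $S'$ and intersect $\Gamma$ and $\Lambda$ with $\mathbf G(\mathcal O_{S'})$. By Lemma 6.2, $\Lambda$ is now unbounded in every factor. Let $H$ be the completion. It is unimodular, because $\Gamma$ is dense and has finite abelianization. By (F4) and the normal subgroup theorem, it suffices to show that $d$ is bounded.

For one factor this is Proposition 5.2. For several factors, Propositions 6.3 and 6.4 show that $d$ is sublinear. By Lemma 7.1, it remains to prove that $H$ has property (T).

If it does not, then some continuous affine isometric action of $H$ has no almost fixed points for $\Gamma$. Apply (S2) to its linear part, obtaining a subrepresentation $\mathcal H'$ and a factor $G_v$. By density, $\mathcal H'$ is $H$-invariant. So vectors fixed by open subgroups of $H$ are dense in $\mathcal H'$.

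Each such vector is fixed by a finite index subgroup of $\Lambda$, which is unbounded in $G_v$. By (F2), the vector is fixed by $G_v$. Thus $G_v$ acts trivially on $\mathcal H'$. Since $G_v$ is perfect, its first cohomology with these coefficients vanishes. This contradicts (S2). ∎

## 8. The remaining case: archimedean rank one

Assume that $G_\infty$ has rank one, so that $G_f\ne1$, and that $\Lambda$ is infinite, commensurated and bounded in $G_f$. Fix a compact open subgroup $K\le G_f$, and put $\Delta=\Gamma\cap(G_\infty\times K)$. We may assume $\Lambda\le\Delta$. We must prove $[\Delta:\Lambda]<\infty$.

Let $H$ be the closure of $\Gamma$ in $\operatorname{Sym}(\Gamma/\Lambda)\times G_f$, with projection $p:H\to G_f$. The closure $U$ of $\Lambda$ is compact open, and $\Gamma\cap U=\Lambda$. The open subgroup $O=p^{-1}(K)$ is the closure of $\Delta$. It is unimodular because $H$ is. We use the notation of §7 for $\Delta$ and $O$, and we verify the two hypotheses of Lemma 7.1.

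### Hecke averages

Identify $\Gamma$ with its image in $G_\infty$. Then $X_0=\Delta\backslash G_\infty$ is identified with $X/K$. Choose an equivariant nearest point map $g\mapsto\lfloor g\rfloor\in\Delta$, as in §2, and put
$$r_0(g)=|\lfloor g\rfloor^{-1}g|,\qquad\alpha(g,h)=\lfloor g\rfloor^{-1}\lfloor gh\rfloor.$$
The function $r_0$ has exponential tails, by the proof of (2.1).

For $\tau\in\Gamma$ put $Y_\tau=\Delta\tau\Delta$. Let $\nu_\tau$ be the uniform probability measure on the finite set $\Delta\backslash Y_\tau\subset X_0$. It is right $\Delta$-invariant. The Hecke operator $T_\tau\Phi(g)=\int\Phi(yg)\,d\nu_\tau(y)$ is the operator on $X/K$ that averages over $K\tau_f^{-1}K$. By (F2) and density of $L^2$ in $L^1$, we have $T_\tau\Phi\to\int\Phi$ weakly in $L^1(X_0)$ as $\tau_f\to\infty$.

Fix a continuous, compactly supported probability density $\theta$ on $G_\infty$, positive at $e$. Let $\Psi(g,g')\ge0$ be a Borel function invariant under simultaneous left translation by $\Delta$. Assume that the $L^1(X_0)$ norm of $\Psi_h(g)=\Psi(g,gh)$ is locally bounded in $h$. Put
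$$\bar\Psi(g,g')=\iint\Psi(gu,g'u')\theta(u)\theta(u')\,du\,du'.$$
For each $\gamma\in\Delta$, dominated convergence in $h$ shows that, as $\tau_f\to\infty$,
$$\int\bar\Psi(y,y\gamma)\,d\nu_\tau(y)=\iint T_\tau\Psi_h(u)\,\theta(u)\theta(\gamma^{-1}uh)\,du\,dh\longrightarrow\int_{X_0}\bar\Psi(g,g\gamma)\,dg.\tag{8.1}$$

Note also that $E_\tau=\{y^{-1}\lfloor yu\rfloor:y\in Y_\tau,\ u\in\operatorname{supp}\theta\}$ is a finite subset of $\Gamma$.

**Lemma 8.1.** *The function $d$ is sublinear in the word length of $\Delta$.*

*Proof.* Take $\Psi(g,g')=d(\lfloor g\rfloor^{-1}\lfloor g'\rfloor)$. For $\kappa\in K$, fact (F3) gives $d(\lfloor g\rfloor^{-1}[(g,\kappa)])\le C(1+r_0(g))$. So $\int\Psi_h=\ell(h)+O(1)$, which is $o(|h|)$ by Proposition 4.2.

Let $\ell_\tau(\gamma)$ be the left side of (8.1). It is subadditive on $\Delta$. Since $E_\tau$ is finite, $|\ell_\tau-d|\le C_\tau$.

Given $\varepsilon>0$, choose $T$ so that the limit in (8.1) is less than $\varepsilon T$ for all $\gamma\in\Sigma^T$. Then choose $\tau$ so that $\ell_\tau\le\varepsilon T$ on this finite set. It follows that $d\le\varepsilon nT+C_\tau$ on $\Sigma^{nT}$ for every $n$. ∎

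### Integrability in the cusps

**Lemma 8.2.** *The integral $\int_{X_0}|\alpha(g,h)|_O^2\,dg$ is locally bounded in $h\in G_\infty$.*

*Proof.* This is clear if $X_0$ is compact. Otherwise there is a $\Delta$-invariant family of disjoint open horoballs, forming finitely many orbits and avoiding $\Delta o$, whose complement is cocompact [GR]. We first find a constant $C_0\ge2$, independent of $\tau$, such that
$$|\tau\gamma\tau^{-1}|_O\le C_0|\gamma|_O+C_\tau\qquad(\gamma\in\Delta\cap\tau^{-1}\Delta\tau).\tag{8.2}$$

The Zariski dense discrete group $\Lambda$ contains a loxodromic element $\lambda$. Each set $\{g\lambda^no:n\in\mathbb Z\}$ is at uniformly bounded Hausdorff distance from a complete geodesic, and no complete geodesic lies in a horoball. So some relatively compact open set $\mathcal C\subset X_0$ meets every $\Lambda$-orbit. By compactness, there is a finite set $\Lambda_0\subset\Lambda$ such that every point of $\overline{\mathcal C}\,\Sigma'$ is moved into $\mathcal C$ by an element of $\Lambda_0$.

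Let $|\gamma|_O=n$. The sets $(U\Sigma U)^i=(\Sigma')^iU$ are left $U$-invariant. Working from left to right, we can therefore write
$$\gamma=\lambda'(\sigma_1\lambda_1)\cdots(\sigma_n\lambda_n)\lambda'',\qquad\lambda',\lambda''\in\Lambda,\quad\sigma_i\in\Sigma',\quad\lambda_i\in\Lambda_0,$$
with $\Delta\tau\lambda'(\sigma_1\lambda_1)\cdots(\sigma_i\lambda_i)\in\mathcal C$ for $0\le i\le n$.

Expand $\alpha(\tau,\gamma)$ by the cocycle identity. The $n$ middle terms belong to a finite set independent of $\tau$. The two outer terms belong to the compact set $O\cap E_\tau^{-1}UE_\tau$. Since $\alpha(\tau,\gamma)=\lfloor\tau\rfloor^{-1}\tau\gamma\tau^{-1}\lfloor\tau\rfloor$, this proves (8.2).

As $X_0$ is noncompact, $\mathbf G$ is $k$-isotropic. Hence $k$ has only one archimedean place, and each cusp corresponds to a parabolic $k$-subgroup. Let $N\le G_\infty$ be its unipotent radical, with its standard Carnot norm $\|\cdot\|$. The group $P=\Delta\cap N$ is a cocompact lattice in $N$.

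Since $S$ contains a finite place, there is an $S$-unit of archimedean absolute value greater than one. Evaluate at this unit a $k$-cocharacter defining the parabolic, and take a power. This gives $\tau\in\Gamma$ acting on $N$ as a similarity of ratio $q>1$.

Put $\omega(t)=\max\{|u|_O:u\in P,\ \|u\|\le t\}$. Fix $j$. The subgroup $P\cap\tau^jP\tau^{-j}$ has finite index in $P$. So for large $t$, every $u\in P$ with $\|u\|\le q^jt/2$ has the form $\tau^ju'\tau^{-j}u_0$. Here $u'\in P\cap\tau^{-j}P\tau^j$, $\|u'\|\le t$, and $u_0$ lies in a finite set depending on $j$. By (8.2),
$$\omega(q^jt/2)\le C_0\,\omega(t)+C'_j.$$
Since $j$ is arbitrary, $\omega(t)=O(t^\varepsilon)$ for every $\varepsilon>0$.

Finally, let $h$ range over a compact set, and let $go$ lie deep in a horoball. The orbit points nearest to $go$ and to $gho$ are then within bounded distance of its boundary horosphere. So $\alpha(g,h)=e_1ue_2$, where $e_1,e_2$ lie in a fixed finite set and $u$ lies in one of finitely many groups $P$.

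Since $|\alpha(g,h)|\le2r_0(g)+C$, we have $\|u\|\le Ce^{Cr_0(g)}$. Therefore $|\alpha(g,h)|_O\le C_\varepsilon e^{\varepsilon r_0(g)}$ for every $\varepsilon>0$. The exponential tails of $r_0$ finish the proof. ∎

### Property (T)

**Lemma 8.3.** *The group $O$ has property (T).*

*Proof.* Let $O$ act continuously by affine isometries on a real Hilbert space $\mathcal H$. By §7, it suffices to find almost fixed points for $\Delta$. Choose a $U$-fixed point $\xi_0$, and define the $\Delta$-equivariant map
$$\varphi(g)=\int\lfloor gu\rfloor\xi_0\,\theta(u)\,du.$$
By Lemma 8.2, $B(h)(g)=\varphi(gh)-\varphi(g)$ is a cocycle of $G_\infty$ with values in the unitary representation induced from $\Delta$. Since $G_\infty$ is perfect, its values are orthogonal to the $G_\infty$-invariant vectors.

Let $\mathcal A_\tau$ be the affine Hilbert space of left $\Delta$-equivariant maps $Y_\tau\to\mathcal H$, with the $L^2(\nu_\tau)$ distance. By density, it is also the space of left $O$-equivariant maps $O\tau O\to\mathcal H$. So right translation gives a continuous isometric action of $O$ on $\mathcal A_\tau$. Let $\beta_\tau$ be its cocycle at the point $\varphi|_{Y_\tau}$.

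For $\Psi(g,g')=\|\lfloor g\rfloor\xi_0-\lfloor g'\rfloor\xi_0\|^2$, we have
$$\|\varphi(g)-\varphi(g')\|^2=\bar\Psi(g,g')-\tfrac12\bar\Psi(g,g)-\tfrac12\bar\Psi(g',g').$$
So (8.1) gives $\|\beta_\tau(\gamma)\|\to\|B(\gamma)\|$ for every $\gamma\in\Delta$. By the cocycle identity and polarization, all inner products between $\Delta$-translates of these vectors converge as well.

Take $W$ and $E$ from Lemma 7.2, and fix $\varepsilon>0$. The group $\Delta\cap W$ has finite index in $\Lambda$, so it is unbounded in $G_\infty$. By (F2), it contains elements $\lambda_1,\dots,\lambda_n$ with
$$\Big\|\frac1n\sum_i\lambda_iB(\gamma)\Big\|<\varepsilon\qquad(\gamma\in E).$$
For a suitable $\tau$, the same inequalities hold for $\beta_\tau$. Hence $\|P_W\beta_\tau(\gamma)\|<\varepsilon$ on $E$. Lemma 7.2 gives $\psi\in\mathcal A_\tau$ with $\|\gamma\psi-\psi\|\le3\varepsilon|\gamma|_O$ for all $\gamma\in\Delta$.

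We transfer $\psi$ back to $\mathcal H$. Put $n_\tau=|Y_\tau/\Delta|=|\Delta\backslash Y_\tau|$; these numbers agree because conjugate lattices have equal covolume. Define the $\Delta$-equivariant map
$$\tilde\psi(g)=\frac1{n_\tau}\sum_{y\in Y_\tau/\Delta}\psi\big(y\lfloor y^{-1}g\rfloor\big).$$
In each term, choose the representative $y$ for which $x=y^{-1}g$ satisfies $\lfloor x\rfloor=e$. The increment of that term from $g$ to $gh$ is $\psi(y\alpha(x,h))-\psi(y)$. Convexity and unfolding give
$$\int_{X_0}\|\tilde\psi(gh)-\tilde\psi(g)\|^2dg\le\int_{X_0}\|\alpha(x,h)\psi-\psi\|^2dx\le9\varepsilon^2\int_{X_0}|\alpha(x,h)|_O^2\,dx.$$

Put $\xi=\int\tilde\psi(u)\theta(u)\,du$. For $\sigma\in\Sigma$,
$$\sigma\xi-\xi=\iint\big(\tilde\psi(\sigma u')-\tilde\psi(u)\big)\theta(u)\theta(u')\,du\,du'.$$
Substitute $h=u^{-1}\sigma u'$, which ranges over a fixed compact set. The preceding estimate and Lemma 8.2 give $\|\sigma\xi-\xi\|\le C\varepsilon$, with $C$ independent of $\tau$ and $\varepsilon$. ∎

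### End of the proof of Theorem A

By Lemmas 7.1, 8.1 and 8.3, $d$ is bounded on $\Delta$. By (F4), $\Lambda$ is commensurable with a normal subgroup of $\Delta$. The closure of that subgroup is a compact open normal subgroup of $O$. What remains is a case of the theorem of Fisher, Mj and van Limbeek [FMvL] on normal subgroups with dense commensurator. We give a direct proof.

First, $p(U)$ is open in $G_f$. To see this, fix a rational prime $q$ and consider the closure of $\Lambda$ in the product of the factors above $q$. Its $q$-adic Lie algebra is normalized by the dense group $\Gamma$, so it is an ideal. It projects nontrivially to each factor, because $\Lambda$ is infinite. Hence this closure is open. These closures are virtually pro-$q$ for distinct primes $q$, so $p(U)$ is open.

It follows that $p$ is onto. Put $H_0=\ker p$. Then $H/H_0\cong G_f$ and $O/H_0\cong K$. In particular, $H_0$ has property (T).

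Let $R$ be the union of the compact normal subgroups of $H_0$. It is open in $H_0$ and normal in $H$. The discrete group $Q=H_0/R$ has property (T), so it is finitely generated. The conjugation action of $H$ on $Q$ therefore has open kernel.

The induced map $G_f\to\operatorname{Out}(Q)$ is trivial, since $G_f$ has no proper open normal subgroup. So $H$ maps onto $\operatorname{Inn}(Q)$ with open kernel. The restriction to $\Gamma$ is still onto, and its kernel contains a finite index subgroup of $\Lambda$. By the normal subgroup theorem, $\operatorname{Inn}(Q)$ is finite. Thus $Q$ is virtually abelian with property (T), and hence finite.

The group $R$ is therefore compactly generated. It is a directed union of compact open subgroups, so it is compact. Hence $H_0$ and $O$ are compact, and
$$[\Delta:\Lambda]=[O:U]<\infty.\qquad∎$$
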